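\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newenvironment{pf}{\par\medskip\noindent{\em Proof. }}{\hfill $\square$\par\medskip}
\newenvironment{pfof}[1]{\par\medskip\noindent{\em Proof of #1. }}{\hfill $\square$\par\medskip}

\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Heis}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{Five-dimensional representations of\\ 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

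\begin{document}

\maketitle

\begin{abstract}
We prove that every finitely generated 3-manifold group has a subgroup of finite index that embeds in $SL_5(\C)$. This settles the virtual form of the problem, which goes back to Thurston and Button, of representing all 3-manifold groups faithfully in a single dimension. We also prove that the fundamental group of a closed, orientable, irreducible 3-manifold has a faithful representation whose dimension depends only on which manifolds occur as JSJ pieces, and not on how often they occur or how they are glued.
\end{abstract}

A group is \emph{virtually linear in dimension $n$} if some subgroup of finite index embeds in $GL_n(\C)$. Thurston asked whether every finitely generated 3-manifold group embeds in $GL_4(\R)$ (Problem 3.33 in \cite{kirby}). Button \cite{button} found graph manifolds for which the answer is no, and asked whether there is any $n$ such that all finitely generated 3-manifold groups embed in $GL_n(\C)$. The purpose of this paper is to answer that question up to finite index.

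It has only recently become known that each of these groups is linear in \emph{some} dimension. For non-positively curved manifolds, linearity is a consequence of virtual specialness, proved by Agol \cite{agol}, Wise \cite{wise_book}, Liu \cite{liu} and Przytycki and Wise \cite{pw}. The remaining graph manifolds were dealt with by Wise \cite{wise_graph} and by Wu and Ye \cite{wu_ye}. Wise's theorem also controls the dimension: the fundamental group of a closed, non-geometric graph manifold virtually embeds in $GL_5(\Q[u])$.

Geometric manifolds present no difficulty, so what is left is the case of \emph{mixed} manifolds, whose JSJ decomposition is non-trivial and has a hyperbolic piece. Their faithful representations come from embeddings in right-angled Artin groups \cite{pw}. The dimension so obtained depends on the number of hyperplanes in a special cube complex, and gives no uniform bound, even virtually. Our main theorem is that dimension five always suffices.

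\begin{letterthm}\label{t:Main}
Every finitely generated 3-manifold group has a subgroup of finite index that embeds in $SL_5(\C)$.
\end{letterthm}

Some 3-manifold groups are not virtually linear in dimension three (Remark \ref{r:Lower}), so the optimal constant is four or five. We do not know which.

Button's question as he posed it, without passing to a subgroup, is not settled here. However, the index in Theorem \ref{t:Main} can be controlled, and our second theorem shows that neither the number of JSJ tori nor the gluing maps can be the source of a negative answer.

\begin{letterthm}\label{t:Stock}
Let $\W$ be a finite set of compact 3-manifolds. There is an integer $n$ such that $\pi_1(M)$ embeds in $GL_n(\C)$ whenever $M$ is a closed, orientable, irreducible 3-manifold each of whose JSJ pieces is homeomorphic to a member of $\W$.
\end{letterthm}

The obstacle to both theorems is that the two sides of a JSJ torus give it different cusp shapes, so the holonomy representations of the pieces do not fit together. We overcome this by giving each piece a second representation, which imitates the cusp shapes of all its neighbours at once. Let $\Heis$ be the Heisenberg group of upper unitriangular complex $3\times 3$ matrices, and identify its centre with $\C$.

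\begin{letterthm}\label{t:Heisenberg}
Let $W$ be a compact, orientable 3-manifold with non-empty boundary whose interior is hyperbolic of finite volume. There is a finite cover $W'\to W$ with the following property. For any $\mu\in H^1(\partial W;\C)$ that is non-zero on every component of $\partial W$, there is a homomorphism $\pi_1(W')\to\Heis$ that maps the fundamental group of each boundary torus of $W'$ into the centre, by a non-zero multiple of the pullback of $\mu$.
\end{letterthm}

Our strategy comes from the work of Wilton and Zalesskii on conjugacy separability of graph manifold groups \cite{wz}. They glue finite quotients of the pieces that have been made to agree on the tori, and they control the action on a Bass--Serre tree in finite quotients by combining acylindricity with separability of double cosets. We use the first of these ideas to assemble our covering spaces. The second proves Theorem \ref{t:Heisenberg}, although we apply it inside a hyperbolic piece, to the tree dual to a non-fibred cohomology class. The construction that we carry out in that tree is modelled on the tubing of parallel surfaces in a cyclic cover, due to Freedman and Freedman \cite{ff} and developed in \cite{clr,cl}.

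The representations of the pieces are put together using Theorem \ref{t:Combination}. Its proof is a leading-coefficient argument of a familiar kind, going back at least to Shalen \cite{shalen}; see \cite{dt,wise_tubular} for recent versions. When there are no hyperbolic pieces, Theorem \ref{t:Main} adds nothing of substance to \cite{wise_graph}.

\section{Hyperbolic and Seifert-fibred pieces}

\subsection{Basic notions}

We use the Geometrization Theorem freely, and refer to \cite{afw} for standard facts about 3-manifolds. Manifolds and covers are connected unless we say otherwise.

\begin{defn}
A \emph{block} is a compact, orientable 3-manifold $W$ with non-empty boundary that either has hyperbolic interior of finite volume or is Seifert-fibred over an orbifold of negative Euler characteristic. We write $F_W$ for the normal subgroup of $\pi_1(W)$ generated by a regular fibre in the second case, and put $F_W=1$ in the first.
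\end{defn}

A \emph{peripheral subgroup} of $\pi_1(W)$ is the stabilizer of a boundary plane of the universal cover. Distinct planes have distinct stabilizers, and every peripheral subgroup $P\cong\Z^2$ contains $F_W$. A class $\mu\in H^1(\partial W;\C)$ determines homomorphisms $\mu_P:P\to\C$, compatible with conjugation.

\begin{defn}
Let $\W$ be a set of blocks. A closed 3-manifold is \emph{assembled from $\W$} if it is obtained by gluing copies of members of $\W$ along their boundary tori, in such a way that on any torus with Seifert-fibred blocks on both sides the two fibres are linearly independent in homology.
\end{defn}

The following is standard; see Sections 2.2 and 2.3 of \cite{wz}. The double covers serve to remove twisted interval bundles over the Klein bottle.

\begin{lem}\label{l:JSJ}
Let $M$ be a closed, orientable, irreducible 3-manifold with non-trivial JSJ decomposition. Then $M$ has a cover of degree at most two that either is a torus bundle over the circle or is assembled from those JSJ pieces of $M$ that are blocks.
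\end{lem}

\subsection{Compatible covers}

The next result is Theorem 3.2 of \cite{wz}, which rests on Lemmas 5 and 6 of \cite{hamilton}. It is stated there for the pieces of a given manifold, but the proof uses only the list of pieces.

\begin{thm}[Hamilton, Wilton--Zalesskii]\label{t:Characteristic}
Let $\W$ be a finite set of blocks and let $n\geq 1$. There is a positive multiple $m$ of $n$ such that, for each $W\in\W$, some normal subgroup $L_W$ of finite index in $\pi_1(W)$ satisfies $L_W\cap P=mP$ for every peripheral subgroup $P$.
\end{thm}

We need the resulting efficiency of the decomposition in a form that does not depend on the gluing.

\begin{lem}\label{l:Covers}
Let $\W$ be a finite set of blocks, and for each $W\in\W$ let $K_W$ have finite index in $\pi_1(W)$. There are finite-index normal subgroups $K'_W\lhd\pi_1(W)$ contained in $K_W$, and an integer $d$, such that every $M$ assembled from $\W$ has a cover $M'$ of degree at most $d$ in which:
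\begin{enumerate}
\item every block lying over a copy of $W$ is the cover corresponding to $K'_W$;
\item no block is glued to itself.
\end{enumerate}
\end{lem}
\begin{pf}
We may assume that each $K_W$ is normal. Let $n$ be a common multiple of their indices, apply Theorem \ref{t:Characteristic}, and set $K'_W=K_W\cap L_W$. Then $K'_W\cap P=mP$ for every peripheral subgroup $P$. Let $d_0$ be a common multiple of the indices of the $K'_W$.

Over each block of $M$, take enough copies of the cover corresponding to $K'_W$ to make up a disconnected cover of degree $d_0$. Over either side of a torus of $M$ we now have $d_0/m^2$ copies of the cover corresponding to $m\Z^2\subset\Z^2$. This subgroup is characteristic, so the gluing maps lift. Any component of the resulting cover satisfies the first condition. If its dual graph is not bipartite, pull back the bipartite double cover of that graph. Thus $d=2d_0$ will do.
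\end{pf}

\subsection{Cusp shapes}

\begin{lem}\label{l:Shapes}
Let $W$ be a block. There are a class $\tau\in H^1(\partial W;\C)$, a subgroup $K$ of finite index in $\pi_1(W)$, a representation $\sigma:K\to SL_2(\C)$ and, for each peripheral subgroup $P$, a basis $x_P,y_P$ of $\C^2$, such that:
\begin{enumerate}
\item $\sigma(p)x_P=x_P$ and $\sigma(p)y_P=y_P+\tau_P(p)x_P$ for $p\in P\cap K$;
\item if $g\in K$ and $\sigma(g)x_Q\in\C x_P$ then $gQg^{-1}=P$;
\item $\ker\tau_P=F_W$ and $\ker\sigma=K\cap F_W$.
\end{enumerate}
\end{lem}
\begin{pf}
There is a homomorphism $\bar\sigma:\pi_1(W)\to PSL_2(\C)$ with discrete image and kernel $F_W$. In the hyperbolic case it is the holonomy. In the Seifert-fibred case it comes from a complete hyperbolic structure of finite area on the interior of the base orbifold, and the inclusion of $\mathrm{Isom}(\mathbb{H}^2)$ in $PSL_2(\C)$. In both cases each $\bar\sigma(P)$ is a non-trivial parabolic group, and distinct peripheral subgroups have distinct fixed points in $\C P^1$. Moving the fixed point to infinity, $P$ acts on $\C$ by translations. Doing so for one $P$ in each conjugacy class defines $\tau$.

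Choose a subgroup $K_0$ of finite index with torsion-free image. This image lifts to $SL_2(\C)$ by \cite{culler}, which defines $\sigma$. Theorem \ref{t:Characteristic}, applied with $n=2$ to the cover corresponding to $K_0$, gives a subgroup $K\leq K_0$ of finite index such that every element of $P\cap K$ is a square in $P\cap K_0$. Hence $\sigma(P\cap K)$ is unipotent. Take $x_P$ in its fixed line and scale $y_P$ so that (1) holds. The other assertions follow from the properties of $\bar\sigma$.
\end{pf}

We call $\tau$ the \emph{shape} of $W$.

\subsection{Subgroups of hyperbolic blocks}

Here are the facts about hyperbolic 3-manifolds that we shall quote.

\begin{thm}\label{t:Facts}
Let $W$ be a hyperbolic block and let $G=\pi_1(W)$.
\begin{enumerate}
\item {\rm(Agol, Calegari--Gabai, Canary; see Chapter 4 of \cite{afw}.)} A finitely generated subgroup of $G$ is either geometrically finite or commensurable with the fibre group of a finite cover of $W$ that fibres over the circle.
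\item {\rm(Wise \cite{wise_book}, Minasyan--Mineh \cite{mm}.)} If $A,B\leq G$ are finitely generated and $g\in G$ then $BgA$ is closed in the profinite topology on $G$.
\item {\rm(Wise \cite{wise_book}, Chesebro--DeBlois--Wilton \cite{cdw}.)} Each peripheral subgroup is a retract of a subgroup of finite index in $G$.
\item {\rm(Cooper--Long--Reid \cite{clr}.)} Some finite cover of $W$ contains a closed, orientable, embedded, non-separating surface.
\item {\rm(Stallings \cite{stallings}, Thurston \cite{thurston}.)} The Thurston norm on $H^1(W;\R)$ is a norm, and is the maximum of finitely many rational linear functions. It is linear near any epimorphism $G\to\Z$ with finitely generated kernel.
\end{enumerate}
\end{thm}

An epimorphism to $\Z$ is \emph{non-fibred} if its kernel is not finitely generated.

\begin{lem}\label{l:Classes}
Every hyperbolic block has a finite cover $W_1$ with the following property. If $W_1$ has $r$ boundary tori, then there are non-fibred epimorphisms $\phi_0,\ldots,\phi_r:\pi_1(W_1)\to\Z$, any two of which are linearly independent on every boundary torus.
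\end{lem}
\begin{pf}
Let $W_1$ be a finite regular cover that factors through the cover in Theorem \ref{t:Facts}(4) and, for one peripheral subgroup in each conjugacy class, through the cover in Theorem \ref{t:Facts}(3). The retractions and the deck transformations show that $H^1(W_1;\Q)$ surjects onto the first cohomology of every boundary torus. A generic choice of $\phi_0,\ldots,\phi_r\in H^1(W_1;\Q)$ therefore satisfies the independence condition.

The non-separating surface provides a non-zero class $\gamma\in H^1(W_1;\Q)$ that vanishes on the boundary. The function $q\mapsto\|\phi_j+q\gamma\|$ is a maximum of finitely many rational affine functions and tends to infinity in both directions, so it has a corner at some $q_j\in\Q$. Replace $\phi_j$ by the primitive integral class on the ray through $\phi_j+q_j\gamma$. This class is non-fibred by Theorem \ref{t:Facts}(5), and on the boundary we have only rescaled $\phi_j$.
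\end{pf}

\section{Heisenberg representations}

Writing $E_{ij}$ for the matrix units, put
\[
X=I+E_{12},\qquad Y(c)=I+cE_{23},\qquad Z(c)=I+cE_{13}
\]
for $c\in\C$. The elements $Z(c)$ form the centre of $\Heis$, and
\[
[X,Y(c)]=XY(c)X^{-1}Y(c)^{-1}=Z(c).
\]
Most of this section is devoted to the following proposition. It allows us to rescale a non-fibred class independently on the different cusps.

\begin{prop}\label{p:Rescale}
Let $W$ be a hyperbolic block, let $G=\pi_1(W)$, and let $P_1,\ldots,P_r$ represent the conjugacy classes of peripheral subgroups. Let $\phi:G\to\Z$ be a non-fibred epimorphism that is non-zero on every $P_i$. Then $G$ has a subgroup $K$ of finite index such that, for any $c_1,\ldots,c_r\in\C$, there is a homomorphism $\theta:K\to\Heis$ with
\[
\theta(p)=Z(c_i\phi(p))
\]
whenever $p\in K$ lies in a $G$-conjugate of $P_i$.
\end{prop}

We keep this notation until the proposition is proved. Let $N=\ker\phi$, and let $\cP$ be the set of all peripheral subgroups, with the action $g\cdot P=gPg^{-1}$. As each $\phi(P_i)$ has finite index in $\Z$, the set $N\backslash\cP$ is finite.

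\subsection{The dual tree}

Represent $\phi$ by a smooth map $W\to\R/\Z$ that is linear on each boundary torus and has $0$ as a regular value. Lift it to a function $\widetilde W\to\R$ on the universal cover, and let $T$ be the graph dual to the preimage of $\Z$. It is a tree because $\widetilde W$ is simply connected. Every edge of $T$ has an integer \emph{level}, and is oriented in the direction in which the function increases. An element $g\in G$ preserves orientations and raises levels by $\phi(g)$.

There are finitely many orbits of edges. Each edge stabilizer $G_e$ is the image of the fundamental group of a compact surface, and so is a finitely generated subgroup of $N$.

The boundary plane stabilized by $P\in\cP$ meets each integer level in a single line. It therefore determines a line $\ell_P$ in $T$ with exactly one edge at every level. An element $p\in P$ translates $\ell_P$ by $\phi(p)$, so the infinite cyclic group $P\cap N$ fixes $\ell_P$ pointwise. Thus the action on $T$ is not acylindrical, but the next lemma is an adequate substitute. Compare the bound on product regions in \cite{cl}.

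\begin{lem}\label{l:Overlap}
There is an integer $D\geq 1$ such that, for distinct $P,Q\in\cP$, the lines $\ell_P$ and $\ell_Q$ share at most $D$ edges.
\end{lem}
\begin{pf}
First, every $G_e$ is geometrically finite. If not then, by Theorem \ref{t:Facts}(1), $G$ has a subgroup $G_0=S\rtimes\Z$ of finite index with $S$ finitely generated and commensurable with $G_e$. As $\phi$ vanishes on $S$ but not on $G_0$, we have $N\cap G_0=S$. So $N$ is finitely generated, contrary to hypothesis.

Remove from $\mathbb{H}^3$ an invariant family of disjoint open horoballs centred at the parabolic fixed points of $G$, and call what remains $\Theta$. Choose a compact set $\Delta\subset\Theta$ with $G\Delta=\Theta$. When $G_e$ is non-elementary, let $C_e$ be the convex hull of its limit set. Geometric finiteness implies that $G_e$ acts cocompactly on $C_e\cap\Theta$. Since $G$ acts properly, the elements $g$ for which $gC_e$ meets $\Delta$ lie in finitely many cosets $gG_e$. Hence $C_e$ meets $\Delta$ for only finitely many edges $e$, say at most $D$. By equivariance, no point of $\Theta$ lies in $C_e$ for more than $D$ edges $e$.

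If $e$ lies on both $\ell_P$ and $\ell_Q$ then $G_e$ contains $P\cap N$ and $Q\cap N$. So $G_e$ is non-elementary, and $C_e$ contains the geodesic joining the fixed points of $P$ and $Q$. This geodesic meets $\Theta$, and the lemma follows.
\end{pf}

Fix $k=2D+1$. Let $\Omega$ be the bipartite graph whose vertices are the elements of $\cP$ and the edges of $T$ at levels $0$, $k$, $2k$ and $3k$, in which $P$ is joined to the four edges of $\ell_P$ at these levels. The group $N$ acts on $\Omega$ with finite quotient and finitely generated vertex stabilizers.

\begin{lem}\label{l:Forest}
The graph $\Omega$ is a forest.
\end{lem}
\begin{pf}
Suppose that $e_0,Q_1,e_1,\ldots,Q_s,e_s=e_0$ is an embedded cycle. Let $\gamma_j$ be the segment of $\ell_{Q_j}$ from the midpoint of $e_{j-1}$ to the midpoint of $e_j$. These are distinct edges of $\ell_{Q_j}$, so their levels differ and $\gamma_j$ has length at least $k>2D$. By Lemma \ref{l:Overlap}, consecutive segments overlap in length at most $D$. When the overlaps are cancelled from the path $\gamma_1\cdots\gamma_s$, a non-degenerate part of each $\gamma_j$ survives, and we are left with a non-trivial path in $T$ without backtracking. Its endpoints coincide, which is impossible in a tree.
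\end{pf}

\subsection{Separating double cosets}

Let $\Omega^{\rm ev}$ be the subgraph of $\Omega$ spanned by $\cP$ and the edges of $T$ at levels $0$ and $2k$. Define $\Omega^{\rm odd}$ in the same way using levels $k$ and $3k$. A subset of $\cP$ is \emph{even} if it is the intersection of $\cP$ with a union of components of $\Omega^{\rm ev}$; \emph{odd} subsets are defined using $\Omega^{\rm odd}$.

By Lemma \ref{l:Forest}, each point of $\cP$ is the intersection of an even set with an odd set. We now show that enough of this survives in a finite quotient.

\begin{lem}\label{l:Separate}
There is a normal subgroup $H$ of finite index in $G$ such that the following holds for $U=H\cap N$. For each $i$ there are a $U$-invariant even set $\cA_i$ and a $U$-invariant odd set $\cB_i$ with
\[
P_i\in\cA_i\cap\cB_i\subset G\cdot P_i.
\]
\end{lem}
\begin{pf}
The conclusion persists when $H$ is made smaller, so we may treat each $i$ separately. Let $\cA$ be the smallest even set and $\cB$ the smallest odd set containing $P_i$. The subgraphs $\Omega^{\rm ev}$ and $\Omega^{\rm odd}$ of the forest $\Omega$ have no edge in common, so
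\begin{equation}\label{e:Meet}
\cA\cap\cB=\{P_i\}.
\end{equation}
Let $A$ be the stabilizer in $N$ of the component of $\Omega^{\rm ev}$ that contains $P_i$. It acts on this connected graph with finite quotient and finitely generated vertex stabilizers. Hence $A$ is finitely generated and has finitely many orbits on $\cA$. Note also that $A$ contains the stabilizer in $N$ of each member of $\cA$. Define $B$ similarly, using $\Omega^{\rm odd}$.

Consider an orbit $A\cdot Q\subset\cA\smallsetminus G\cdot P_i$ and an orbit $B\cdot R\subset\cB$. The set of elements of $N$ that carry a member of the first to a member of the second is either empty or a double coset $BgA$, where $g\in N$ and $g\cdot Q=R$. By (\ref{e:Meet}), it does not contain the identity. There are finitely many such pairs of orbits, so by Theorem \ref{t:Facts}(2) some normal subgroup $H$ of finite index misses all these double cosets.

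Put $\cA_i=U\cdot\cA$ and $\cB_i=U\cdot\cB$. These sets are even and odd respectively, because $U\leq N$. If their intersection had a member outside $G\cdot P_i$ then an element of $U$ would carry a member of $\cA\smallsetminus G\cdot P_i$ into $\cB$, contrary to the choice of $H$.
\end{pf}

\subsection{Proof of Theorem \ref{t:Heisenberg}}

A \emph{labelling} is a function $\lambda$ from the edges of $T$ to $\Heis$. For vertices $x$ and $y$, let $\lambda[x,y]$ be the ordered product of the labels along the geodesic from $x$ to $y$, a label being inverted when its edge is crossed downwards. Since $T$ is a tree, $\lambda[x,y]\lambda[y,z]=\lambda[x,z]$. It follows that if $\lambda$ is invariant under a subgroup $K$ then
\begin{equation}\label{e:Theta}
\theta(g)=\lambda[x,gx]
\end{equation}
defines a homomorphism $K\to\Heis$, and that changing the base vertex $x$ conjugates $\theta$.

The plan is to write commutators along the lines $\ell_P$. We need a large number of them, but they can be placed at different levels so that they do not interfere. This is the reason why the size of the matrices does not grow.

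\begin{pfof}{Proposition \ref{p:Rescale}}
Take $H$, $U$, $\cA_i$ and $\cB_i$ from Lemma \ref{l:Separate}, and note that $U$ is normal in $G$.

\medskip
{\it Step 1.} For $c\in\C$, define a $U$-invariant labelling $\lambda_{i,c}$ as follows. For each $P\in\cA_i$, label the edges of $\ell_P$ at levels $0$ and $2k$ by $X$ and $X^{-1}$ respectively. For each $P\in\cB_i$, label the edges of $\ell_P$ at levels $k$ and $3k$ by $Y(c)$ and $Y(c)^{-1}$ respectively. Label all other edges by the identity.

Because $\cA_i$ is even, a line $\ell_P$ with $P\notin\cA_i$ has trivial labels at levels $0$ and $2k$. The same goes for $\cB_i$ at levels $k$ and $3k$. So the product of the labels along $\ell_P$, read upwards, is $[X,Y(c)]=Z(c)$ if $P\in\cA_i\cap\cB_i$, and is trivial otherwise.

For $g\in G$, consider the translate $g\lambda_{i,c}:e\mapsto\lambda_{i,c}(g^{-1}e)$. It is $U$-invariant and is supported on the levels in $[\phi(g),\phi(g)+3k]$. Its product along $\ell_P$ is $Z(c)$ if $P\in g\cdot(\cA_i\cap\cB_i)$, and is trivial otherwise.

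\medskip
{\it Step 2.} The group $G$ acts on the finite set $U\backslash\cP$. Let $J$ be the kernel of this action, which has finite index and preserves each $\cA_i\cap\cB_i$. For each $i$, choose coset representatives $g_{i1},\ldots,g_{iq}$ for $J$ in $G$. The function
\[
P\mapsto\#\{j\mid P\in g_{ij}\cdot(\cA_i\cap\cB_i)\}
\]
is $G$-invariant. By Lemma \ref{l:Separate} it takes a positive value $m_i$ on $G\cdot P_i$ and vanishes elsewhere.

Since $\phi(J)\neq 0$, we can choose the representatives so that the $rq$ intervals $[\phi(g_{ij}),\phi(g_{ij})+3k]$ are pairwise disjoint and lie in $[0,\infty)$. Choose $h\in H$ such that $n=\phi(h)$ is greater than all their endpoints, and set
\[
K=H\cap\phi^{-1}(n\Z)=U\rtimes\langle h\rangle.
\]

\medskip
{\it Step 3.} Let $c_1,\ldots,c_r$ be given. The labellings $g_{ij}\lambda_{i,\,nc_i/m_i}$ are supported on disjoint intervals of levels, so together they define a $U$-invariant labelling $\lambda$ of the edges with levels in $[0,n)$. If $P\in G\cdot P_i$ then its product along this part of $\ell_P$ is $Z(nc_i/m_i)^{m_i}=Z(nc_i)$. Extend $\lambda$ to all of $T$ by making it $h$-invariant. As $h$ normalizes $U$, the result is $K$-invariant. As $h$ preserves $G\cdot P_i$, the product along the part of $\ell_P$ with levels in $[an,(a+1)n)$ is $Z(nc_i)$ for every $a\in\Z$.

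Define $\theta$ by (\ref{e:Theta}). Let $P\in G\cdot P_i$ and $p\in P\cap K$, so that $\phi(p)=an$ for some integer $a$. If $y$ is the vertex of $\ell_P$ between levels $-1$ and $0$ then
\[
\lambda[y,py]=Z(nc_i)^a=Z(c_i\phi(p)).
\]
This element is central and is conjugate to $\theta(p)$, so it equals $\theta(p)$.
\end{pfof}

\begin{pfof}{Theorem \ref{t:Heisenberg}}
Take $W_1$ and $\phi_0,\ldots,\phi_r$ from Lemma \ref{l:Classes}. Apply Proposition \ref{p:Rescale} to $W_1$ and each $\phi_j$, let $K$ be the intersection of the resulting subgroups, and let $W'$ be the corresponding cover.

Given $\mu$, let $\mu_1,\ldots,\mu_r$ be its pullbacks to the boundary tori of $W_1$. Each $\mu_i$ is non-zero, and so is proportional to the restriction of at most one $\phi_j$. Hence one of these $r+1$ classes, say $\phi$, is proportional to $\mu_i$ on the $i$th torus for no $i$. Let $\psi$ be any of the others. On the $i$th torus, $\phi$ and $\psi$ form a basis for cohomology and the $\psi$-coordinate of $\mu_i$ is non-zero. So there are $\kappa_i\neq 0$ and $c_i$ such that
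\[
\kappa_i\mu_i=\psi+c_i\phi
\]
on that torus. If $\theta$ is the homomorphism that Proposition \ref{p:Rescale} associates to $\phi$ and $c_1,\ldots,c_r$, then $g\mapsto\theta(g)Z(\psi(g))$ has the required property.
\end{pfof}

\begin{rem}
Theorem \ref{t:Heisenberg} is false if $\Heis$ is replaced by its centre. Indeed, choose $\mu$ so that $i\int\mu\wedge\bar\mu>0$ on each boundary torus. A class $\alpha\in H^1(W';\C)$ that restricts to a non-zero multiple of $\mu$ on each torus would satisfy $i\int_{\partial W'}\alpha\wedge\bar\alpha>0$, contradicting Stokes' theorem.
\end{rem}

\subsection{Seifert-fibred blocks}

The analogue for Seifert-fibred blocks is elementary. It is a version with boundary of the usual Heisenberg representation of the group of a circle bundle.

\begin{lem}\label{l:Seifert}
Let $W$ be a Seifert-fibred block. There is a finite cover $W'\to W$ for which the conclusion of Theorem \ref{t:Heisenberg} holds for every $\mu\in H^1(\partial W;\C)$ that is non-zero on the fibre in each boundary torus.
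\end{lem}
\begin{pf}
As the base orbifold has boundary and negative Euler characteristic, we can take $W'=\Sigma\times S^1$, with $\Sigma$ orientable of positive genus. Then
\[
\pi_1(W')=\langle a_1,b_1,\ldots,a_s,b_s,d_1,\ldots,d_r\mid [a_1,b_1]\cdots[a_s,b_s]d_1\cdots d_r\rangle\times\langle z\rangle,
\]
and the boundary tori carry the subgroups $\langle d_i,z\rangle$. Let $\mu_i$ be the pullback of $\mu$ to the $i$th torus and put $c_i=\mu_i(d_i)/\mu_i(z)$. Send
\[
z\mapsto Z(1),\quad d_i\mapsto Z(c_i),\quad a_1\mapsto X,\quad b_1\mapsto Y(-c_1-\cdots-c_r),
\]
and send the other generators to the identity. The relations hold, and the restriction to $\langle d_i,z\rangle$ is $\mu_i/\mu_i(z)$.
\end{pf}

\section{Representations of graphs of groups}

\subsection{A combination theorem for linear groups}

We write vectors as columns and covectors as rows, and we identify edge groups with their images in vertex groups. The last hypothesis below says that a matrix coefficient detects the non-trivial double cosets of edge groups. It takes the place of the separability of double cosets in Theorem 5.2 of \cite{wz}, and is close to the condition on top-left entries in \cite{dt}.

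\begin{thm}\label{t:Combination}
Let $(\G,\Gamma)$ be a finite graph of finitely generated groups in which no edge is a loop, and for each vertex $v$ let $\rho_v:G_v\to SL_n(\C)$ be a faithful representation. Suppose that:
\begin{enumerate}
\item for each edge $e$ there is a representation $\rho_e:G_e\to SL_n(\C)$ that fixes a non-zero vector $u_e$ and a non-zero covector $f_e$, with $f_eu_e=0$;
\item for each endpoint $v$ of $e$ there is $A_{e,v}\in SL_n(\C)$ such that $\rho_v(p)=A_{e,v}\rho_e(p)A_{e,v}^{-1}$ for all $p\in G_e$;
\item writing $u_{e,v}=A_{e,v}u_e$ and $f_{e,v}=f_eA_{e,v}^{-1}$, we have
\[
f_{e,v}\,\rho_v(g)\,u_{e',v}\neq 0
\]
for all edges $e,e'$ at $v$ and all $g\in G_v$, unless $e=e'$ and $g\in G_e$.
\end{enumerate}
Then $\pi_1(\G,\Gamma)$ embeds in $SL_n(\C)$.
\end{thm}\begin{pf}
We use the description of the fundamental group in Section I.5 of \cite{serre}. Orient the edges, and consider the group generated by the vertex groups and the edges, subject to the relations that conjugation by an edge $e$ from $v$ to $w$ carries the copy of $G_e$ in $G_w$ to its copy in $G_v$. The fundamental group at $v_0$ is the subgroup of words that follow closed paths at $v_0$.

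Let $t$ be an indeterminate. Define $\rho=\rho_v$ on $G_v$ and
\[
\rho(e)=A_{e,v}(I+t\,u_ef_e)A_{e,w}^{-1}.
\]
By (1), the middle factor has determinant one, has inverse $I-t\,u_ef_e$ and commutes with $\rho_e(G_e)$. So, by (2), $\rho$ is a homomorphism to $SL_n(\C[t])$.

A non-trivial element of the fundamental group either lies in $G_{v_0}$, where $\rho$ is faithful, or is represented by a reduced word
\[
g=g_0e_1^{\pm1}g_1\cdots e_s^{\pm1}g_s
\]
with $s\geq1$ and $g_j\in G_{v_j}$. Since there are no loops, to be reduced means that $g_j\notin G_{e_j}$ whenever $e_j=e_{j+1}$. The coefficient of $t^s$ in $\rho(g)$ is
\[
\pm\Bigl(\prod_{j=1}^{s-1}f_{e_j,v_j}\,\rho(g_j)\,u_{e_{j+1},v_j}\Bigr)\;\rho(g_0)\,u_{e_1,v_0}\,f_{e_s,v_s}\,\rho(g_s).
\]
By (3), this is a non-zero multiple of a matrix of rank one. Hence $\rho(g)\neq I$.

Finally, all the coefficients that occur lie in a countable subfield of $\C$. Substitute for $t$ a complex number that is transcendental over this subfield.
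\end{pf}

\subsection{Non-geometric manifolds}

\begin{thm}\label{t:Assembled}
Let $\W$ be a finite set of blocks. There is an integer $d$ such that, for every $M$ assembled from $\W$, some subgroup of index at most $d$ in $\pi_1(M)$ embeds in $SL_5(\C)$.
\end{thm}
\begin{pf}
For $W\in\W$, let $K_W$ be the intersection of the subgroup given by Lemma \ref{l:Shapes} with the subgroup given by Theorem \ref{t:Heisenberg} or Lemma \ref{l:Seifert}. Lemma \ref{l:Covers} provides $d$ and, for each $M$, a cover $M'$. Let $(\G,\Gamma)$ be the graph of groups of $M'$, which has no loops. We shall check the hypotheses of Theorem \ref{t:Combination}.

For each block $W$ of $M$, define $\mu\in H^1(\partial W;\C)$ by taking, on each boundary torus, the shape of the block on the other side. By Lemma \ref{l:Shapes}(3), $\mu$ is non-zero on every torus. If $W$ is Seifert-fibred then $\mu$ is also non-zero on its fibre, because the kernel of the neighbouring shape is either trivial or generated by the neighbouring fibre. So Theorem \ref{t:Heisenberg} or Lemma \ref{l:Seifert} applies to $\mu$.

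For each vertex $v$ of $\Gamma$ lying over $W$ we obtain, by restriction, representations $\sigma_v:G_v\to SL_2(\C)$ and $\theta_v:G_v\to\Heis$. Let
\[
\rho_v=\sigma_v\oplus\theta_v,
\]
acting on $\C^5=\C^2\oplus\C^3$. The kernel of $\sigma_v$ is $G_v\cap F_W$, on which $\theta_v$ is injective, so $\rho_v$ is faithful.

Let $e$ be an edge from $v$ to $w$. The shapes on its two sides pull back to homomorphisms $\tau,\tau':G_e\to\C$. With $\delta_1,\ldots,\delta_5$ the standard basis, put
\[
\rho_e(p)=I+\tau(p)E_{12}+\tau'(p)E_{34},\qquad u_e=\delta_1+\delta_3,\qquad f_e=\delta_2^*+\delta_4^*.
\]
Hypothesis (1) is clear.

Inside $G_v$ we have $G_e=G_v\cap P_e$ for a peripheral subgroup $P_e$ of $\pi_1(W)$. Let $x_e,y_e$ be the basis of $\C^2$ attached to $P_e$ by Lemma \ref{l:Shapes}, with dual basis $x_e^*,y_e^*$, and let $\varepsilon_1,\varepsilon_2,\varepsilon_3$ be the standard basis of $\C^3$. For some $\kappa_e\neq 0$ and all $p\in G_e$,
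\[
\sigma_v(p)=I+\tau(p)\,x_ey_e^*,\qquad\theta_v(p)=I+\kappa_e\tau'(p)\,\varepsilon_1\varepsilon_3^*.
\]
Define $A_{e,v}$ by
\[
\delta_1\mapsto x_e,\quad\delta_2\mapsto y_e,\quad\delta_3\mapsto\kappa_e\varepsilon_1,\quad\delta_4\mapsto\varepsilon_3,\quad\delta_5\mapsto c\,\varepsilon_2,
\]
where $c$ is chosen to make the determinant one. At $w$ the roles of $\tau$ and $\tau'$ are reversed, and we define $A_{e,w}$ in the same way with $(\delta_1,\delta_2)$ and $(\delta_3,\delta_4)$ interchanged. This gives hypothesis (2).

The interchange fixes $u_e$ and $f_e$. So at any vertex $v$, and for any incident edge $e$, we have
\[
u_{e,v}=x_e+\kappa_e\varepsilon_1,\qquad f_{e,v}=y_e^*+\varepsilon_3^*,
\]
where $x_e$, $y_e$ and $\kappa_e$ are computed at $v$. Every element of $\Heis$ fixes $\varepsilon_1$, so
\[
f_{e,v}\,\rho_v(g)\,u_{e',v}=y_e^*\,\sigma_v(g)\,x_{e'}.
\]
If this vanishes then $gP_{e'}g^{-1}=P_e$, by Lemma \ref{l:Shapes}(2). Thus $g\in G_v$ carries the boundary plane of $P_{e'}$ to that of $P_e$, which forces $e=e'$ and $g\in G_e$. This is hypothesis (3).
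\end{pf}

\subsection{Proofs of Theorems \ref{t:Main} and \ref{t:Stock}}

It remains to deal with geometric manifolds and connected sums. The first of these is well known.

\begin{lem}\label{l:Geometric}
Let $M$ be closed and orientable. If $M$ is hyperbolic, a torus bundle over the circle, or a circle bundle over an orientable surface of genus at least two, then $\pi_1(M)$ embeds in $SL_5(\C)$.
\end{lem}
\begin{pf}
In the first case, the holonomy lifts to $SL_2(\C)$ \cite{culler}. In the second, $\pi_1(M)=\Z^2\rtimes\Z$. Its affine action on $\Z^2$ gives a representation in $SL_3(\Z)$ that is faithful on $\Z^2$, and to this we add a faithful representation of the quotient $\Z$ in $SL_2(\Z)$.

In the third case, $\pi_1(M)$ is generated by $a_1,b_1,\ldots,a_s,b_s$ and a central element $z$, subject to a relation $[a_1,b_1]\cdots[a_s,b_s]=z^m$. Map it to $\Heis$ by sending $z$, $a_1$ and $b_1$ to $Z(1)$, $X$ and $Y(m)$ and killing the other generators. To this we add a faithful representation of the surface group $\pi_1(M)/\langle z\rangle$ in $SL_2(\R)$.
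\end{pf}

\begin{thm}[Shalen \cite{shalen}]\label{t:Free}
If two countable subgroups of $SL_n(\C)$ contain no non-trivial scalar matrices then their free product embeds in $SL_n(\C)$.
\end{thm}

\begin{pfof}{Theorem \ref{t:Main}}
Let $M$ be a 3-manifold with finitely generated fundamental group. By Scott's core theorem \cite{scott} we may take $M$ to be compact, and after passing to a double cover we may take it to be orientable. Since $M$ is a retract of its double, and the conclusion passes to subgroups, we may also take $M$ to be closed.

Suppose first that $M$ is irreducible. If $\pi_1(M)$ is finite, the trivial subgroup will do. Otherwise $\pi_1(M)$ is torsion-free. If the JSJ decomposition is trivial then $M$ is hyperbolic or Seifert-fibred, and has a finite cover to which Lemma \ref{l:Geometric} applies. If it is non-trivial then Lemma \ref{l:JSJ} gives a finite cover to which Lemma \ref{l:Geometric} or Theorem \ref{t:Assembled} applies.

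In general, the prime decomposition gives $\pi_1(M)=G_1*\cdots*G_s$, where each $G_i$ is infinite cyclic or is one of the groups just considered. Choose torsion-free normal subgroups $K_i\lhd G_i$ of finite index that embed in $SL_5(\C)$. By the Kurosh subgroup theorem, the kernel of
\[
\pi_1(M)\to G_1/K_1\times\cdots\times G_s/K_s
\]
is a free product of finitely many groups, each infinite cyclic or isomorphic to some $K_i$. A torsion-free subgroup of $SL_5(\C)$ contains no non-trivial scalars, so repeated use of Theorem \ref{t:Free} embeds this kernel in $SL_5(\C)$.
\end{pfof}

\begin{pfof}{Theorem \ref{t:Stock}}
Let $d$ be the constant that Theorem \ref{t:Assembled} gives for the set of blocks in $\W$, with $d=1$ if there are none. If the JSJ decomposition of $M$ is non-trivial then, by Lemma \ref{l:JSJ}, Lemma \ref{l:Geometric} and Theorem \ref{t:Assembled}, a subgroup of index at most $2d$ in $\pi_1(M)$ embeds in $SL_5(\C)$. The induced representation of $\pi_1(M)$ is faithful and has dimension at most $10d$. If the decomposition is trivial then $M$ is one of the finitely many members of $\W$, and $\pi_1(M)$ is linear by Theorem \ref{t:Main}.
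\end{pfof}

\begin{rem}\label{r:Lower}
A standard determinant argument (see, for instance, \cite{douba}) shows that five cannot be replaced by three in Theorem \ref{t:Main}. Consider a circle bundle as in Lemma \ref{l:Geometric} with $m\neq 0$. All its finite covers are of the same kind, so it is enough to show that its fundamental group has no faithful representation $\rho$ in $GL_3(\C)$. Each generalized eigenspace of $\rho(z)$ is invariant, and $\rho(z)^m$, being a product of commutators, has determinant one on it. So some power of $\rho(z)$ is a non-trivial unipotent matrix. The centralizer of such a matrix in $GL_3(\C)$ preserves a complete flag and is therefore soluble, which the fundamental group is not.
\end{rem}

\begin{thebibliography}{99}

\bibitem{agol} I.~Agol, The virtual Haken conjecture, with an appendix by I.~Agol, D.~Groves and J.~Manning, \emph{Doc. Math.} 18 (2013).

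\bibitem{afw} M.~Aschenbrenner, S.~Friedl and H.~Wilton, \emph{3-manifold groups}, EMS Series of Lectures in Mathematics, 2015.

\bibitem{button} J.~O.~Button, A 3-manifold group which is not four dimensional linear, \emph{J. Pure Appl. Algebra} 218 (2014).

\bibitem{cdw} E.~Chesebro, J.~DeBlois and H.~Wilton, Some virtually special hyperbolic 3-manifold groups, \emph{Comment. Math. Helv.} 87 (2012).

\bibitem{cl} D.~Cooper and D.~D.~Long, Virtually Haken Dehn-filling, \emph{J. Differential Geom.} 52 (1999).

\bibitem{clr} D.~Cooper, D.~D.~Long and A.~W.~Reid, Essential closed surfaces in bounded 3-manifolds, \emph{J. Amer. Math. Soc.} 10 (1997).

\bibitem{culler} M.~Culler, Lifting representations to covering groups, \emph{Adv. Math.} 59 (1986).

\bibitem{douba} S.~Douba, Virtually unipotent curves in some non-NPC graph manifolds, arXiv:2101.06797.

\bibitem{dt} S.~Douba and K.~Tsouvalas, Matrix entries, unipotents, and linearity of amalgams, arXiv:2603.23969.

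\bibitem{ff} B.~Freedman and M.~H.~Freedman, Kneser--Haken finiteness for bounded 3-manifolds, locally free groups, and cyclic covers, \emph{Topology} 37 (1998).

\bibitem{hamilton} E.~Hamilton, Abelian subgroup separability of Haken 3-manifolds and closed hyperbolic $n$-orbifolds, \emph{Proc. London Math. Soc.} 83 (2001).

\bibitem{kirby} R.~Kirby (ed.), Problems in low-dimensional topology, in \emph{Geometric topology (Athens, GA, 1993)}, Amer. Math. Soc., 1997.

\bibitem{liu} Y.~Liu, Virtual cubulation of nonpositively curved graph manifolds, \emph{J. Topol.} 6 (2013).

\bibitem{mm} A.~Minasyan and L.~Mineh, Quasiconvexity of virtual joins and separability of products in relatively hyperbolic groups, \emph{Algebr. Geom. Topol.} 25 (2025).

\bibitem{pw} P.~Przytycki and D.~T.~Wise, Mixed 3-manifolds are virtually special, \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem{scott} G.~P.~Scott, Compact submanifolds of 3-manifolds, \emph{J. London Math. Soc.} 7 (1973).

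\bibitem{serre} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem{shalen} P.~B.~Shalen, Linear representations of certain amalgamated products, \emph{J. Pure Appl. Algebra} 15 (1979).

\bibitem{stallings} J.~Stallings, On fibering certain 3-manifolds, in \emph{Topology of 3-manifolds and related topics}, Prentice-Hall, 1962.

\bibitem{thurston} W.~P.~Thurston, A norm for the homology of 3-manifolds, \emph{Mem. Amer. Math. Soc.} 59 (1986).

\bibitem{wz} H.~Wilton and P.~Zalesskii, Profinite properties of graph manifolds, \emph{Geom. Dedicata} 147 (2010).

\bibitem{wise_book} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies 209, 2021.

\bibitem{wise_graph} D.~T.~Wise, Linearity of graph manifold groups, arXiv:2610.13801.

\bibitem{wise_tubular} D.~T.~Wise, Linearity of tubular groups, arXiv:2610.12590.

\bibitem{wu_ye} X.~Wu and S.~Ye, 3-manifold groups are linear, arXiv:2610.17608.

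\end{thebibliography}

\end{document}
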